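\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{IntroThm}{Theorem}
\renewcommand{\theIntroThm}{\Alph{IntroThm}}
\theoremstyle{definition}
\newtheorem{Exa}[Thm]{Example}
\newtheorem*{Prob}{Problem}
\numberwithin{equation}{section}

\title{The inverse problem of the flux for embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ends of a complete embedded minimal surface of finite total curvature in $\R^3$ are parallel, and their flux vectors are determined by their logarithmic growths. Listed from bottom to top, the growths form a non-decreasing sequence with sum zero. We prove that for $n\ge4$ ends there is no other restriction: every nonzero sequence of this kind is attained by an embedded surface of genus $n-2$. The problem is reduced to $2n-4$ period equations. We single out a class of solutions, show that they are embedded, and show that their algebraic number is $\pm1$.
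\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M\subset\R^3$ be a connected complete embedded minimal surface of finite total curvature with $n\ge2$ ends. After a rotation, each end is a graph
\[
x_3=a_k\log r+O(1),\qquad r=\sqrt{x_1^2+x_2^2}
\]
(see \cite{sc}). We number the ends from bottom to top and call $a=(a_1,\dots,a_n)$ the {\it growth vector\/} of $M$. The {\it flux vector\/} of the $k$-th end, which is the integral of the conormal around it, equals $2\pi a_k(0,0,1)$. Embeddedness and the {\it flux formula\/} give
\begin{equation}\label{ord}
a_1\le a_2\le\dots\le a_n,\qquad a_1+\dots+a_n=0,
\end{equation}
and $a\ne0$ by the half-space theorem \cite{hm2}.

Kato, Umehara and Yamada asked for a converse of the flux formula among immersed surfaces of genus zero. They proved it for almost all flux data, first for four ends \cite{kuy1} and then for any number of ends \cite{kuy2}. Parallel flux vectors are exceptional in their theory and meet further obstructions \cite[Section 4]{kuy1}. Moreover, the plane and the catenoid are the only embedded examples of genus zero \cite{lr}. For embedded surfaces, therefore, the genus has to be left free.

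\begin{Prob}
Given $a\ne0$ satisfying \eqref{ord}, is there a complete embedded minimal surface of finite total curvature with growth vector $a$?
\end{Prob}

For $n=2$ the catenoid answers this. For $n=3$ there are the Costa--Hoffman--Meeks surfaces and their deformations \cite{co,hm1,hk}. For $n\ge4$, the constructions in the literature reach special growth vectors and their neighborhoods. Wohlgemuth \cite{wo} found examples with four ends. The growths of Kapouleas' surfaces \cite{ka} are close to those of a union of coaxial catenoids and planes. Those of Traizet's surfaces \cite{t1} are close to certain quadrics, which depend on the numbers of necks. For odd $n$, Weber and Wolf \cite{ww} constructed surfaces of genus $n-2$ with $a=(-1,0,\dots,0,1)$ which are embedded outside a compact set. To our knowledge, the set of all growth vectors has not been determined for any $n\ge4$. We determine it for every such $n$.

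\begin{IntroThm}[Theorem \ref{main}]\label{A}
Let $n\ge4$. A nonzero vector $a\in\R^n$ is the growth vector of a complete embedded minimal surface of finite total curvature if and only if it satisfies \eqref{ord}. The surface can be chosen to have genus $n-2$ and to be symmetric in two orthogonal vertical planes. Such a surface also exists for $n=3$ if $a_1<a_2<a_3$ and $a_1+a_2+a_3=0$.
\end{IntroThm}

In particular, any $n\ge4$ parallel vectors with sum zero, not all zero, are the flux vectors of an embedded minimal surface. Equal growths and planar ends are allowed. The genus $n-2$ is the least one permitted by the Hoffman--Meeks conjecture (see \cite{hk}).

Theorem \ref{A} follows by a limiting argument from the next statement. The map $\Pi_n$ and the open set $\cG_n\subset\R^{2n-4}$ are defined explicitly in Section \ref{s2}.

\begin{IntroThm}[Theorems \ref{emb} and \ref{deg}]\label{B}
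Let $n\ge3$, and let $a_1<\dots<a_n$ have sum zero and mutually distinct partial sums. Then every zero of the period map $\Pi_n\colon\cG_n\to\R^{2n-4}$ defines a complete embedded minimal surface of genus $n-2$ with growth vector $a$. The set of zeros is compact, and the degree of $\Pi_n$ at $0$ is $\pm1$.
\end{IntroThm}

Embeddedness comes from the Jacobi field of rotations about the vertical axis, which has a sign on a quarter of the surface (Section \ref{s3}). To compute the degree, we let one boundary curve of this quarter leave its plane of symmetry. As the offset tends to infinity, the top end splits off, and a surface with $n-1$ ends remains. The concavity of the partial sums $-(a_1+\dots+a_k)$ excludes every other degeneration (Section \ref{s4}).

Several ideas come from earlier work. The arrangement of the ends and of the points on the axis is that of the Costa towers of Weber and Wolf \cite{ww}, who also argue by induction from a degenerate surface. The force computation in Section \ref{s4} is a version of Traizet's balancing condition \cite{t1,t2}. The final passage to the limit is in the spirit of Ros \cite{ro}.

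We do not decide whether three ends can occur with $a_1=a_2$ or $a_2=a_3$ in some genus, and we do not prove uniqueness.

\section{Reduction to a period problem}\label{s2}

Let $n\ge2$, and let $a\ne0$ satisfy \eqref{ord}. Put
\[
c_k=-(a_1+\dots+a_k),\qquad c_0=c_n=0,
\]
so that $a_k=c_{k-1}-c_k$. The sequence $(c_k)$ is concave. Hence, for $1\le k\le n-1$,
\begin{equation}\label{conc}
c_k>0,\qquad c_{k-1}\ge\frac{k-1}{k}\,c_k,\qquad c_{k+1}\ge\frac{n-k-1}{n-k}\,c_k.
\end{equation}
We call $a$ {\it admissible\/} if $n\ge4$ or if $a$ is strictly increasing. We call it {\it generic\/} if it is strictly increasing and $c_1,\dots,c_{n-1}$ are mutually distinct. Generic vectors have no zero entry, and they are dense among admissible ones. In this section $a$ is generic.

Choose $2n-2$ real points, called {\it vertices},
\[
q_1<\dots<q_n<h_n<h_{n-1}<\dots<h_3 .
\]
They divide $\R\cup\{\infty\}$ into {\it sides}. These are $\gamma_k=(q_k,q_{k+1})$ for $1\le k\le n-1$, and
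\[
\sigma_n=(q_n,h_n),\qquad \sigma_k=(h_{k+1},h_k)\quad(3\le k<n),\qquad \sigma_2=(h_3,q_1).
\]
For $n=2$ we put $\sigma_2=(q_2,q_1)$. A side is {\it even\/} or {\it odd\/} according to its index. Adjacent sides have opposite parity. Let $D$ be the closed upper half-plane, including $\infty$, with the points $q_k$ removed. Set
\[
dh=-\frac12\sum_{k=1}^n\frac{a_k\,dz}{z-q_k}
=\frac12\sum_{k=1}^{n-1}c_k\Bigl(\frac1{z-q_k}-\frac1{z-q_{k+1}}\Bigr)dz .
\]
We write its primitive as $x_3-i\psi$, where
\begin{equation}\label{psi}
\psi=0\ \text{ on each }\sigma_k,\qquad \psi=\tfrac\pi2c_k\ \text{ on }\gamma_k .
\end{equation}
The harmonic function $\psi$ is bounded.

The form $dh$ vanishes somewhere on each $\gamma_k$ with $a_ka_{k+1}>0$, and this accounts for all its $n-2$ zeros. We call them $b_2,\dots,b_{n-1}$, where $b_k\in\gamma_k$ if $a_k>0$ and $b_k\in\gamma_{k-1}$ if $a_k<0$. The interval between $q_k$ and $b_k$ is called a {\it tail}. Each $\gamma_k$ contains at most one tail, and the rest of $\gamma_k$ is its {\it main part}. Along the real line, $x_3$ increases on the main parts, and decreases on the tails and on the sides $\sigma_k$.

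With $\eps_k=(-1)^k$ and $\kappa>0$, define
\[
g=-\kappa\prod_{k=1}^n(z-q_k)^{\eps_k/2}\prod_{k=2}^{n-1}(z-b_k)^{\eps_k}\prod_{k=3}^n(z-h_k)^{\eps_k/2}.
\]
We use principal branches. The exponents add up to zero. Writing $X=x_1+ix_2=re^{i\theta}$, we define a conformal minimal immersion $x$ of $D$ by
\begin{equation}\label{wei}
dX=\tfrac12\bigl(g\,dh-\overline{g^{-1}dh}\,\bigr),\qquad dx_3=\Re dh .
\end{equation}
Its metric is $\frac12(|g|+|g|^{-1})|dh|$, and its unit normal is
\[
\nu=\frac{(2\Re g,\ 2\Im g,\ 1-|g|^2)}{1+|g|^2}.
\]
It is regular at $b_k$. At $h_k$ it is regular in the coordinate $\sqrt{z-h_k}$, and it has a right-angled corner with vertical normal. Put $\phi=\arg g$. Put $y_k=x_2$ for even $k$, and $y_k=x_1$ for odd $k$.

\begin{Lemma}\label{bdry}
\begin{enumerate}
\item The boundary values of $\phi$ are as follows.
\[
\begin{array}{c|cc}
&\text{main parts}&\text{tails and sides }\sigma_k\\ \hline
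\text{even sides}&0&\pi\\
\text{odd sides}&3\pi/2&\pi/2
\end{array}
\]
In the interior, $0<\phi<3\pi/2$.
\item On a side of index $k$, the coordinate $y_k$ is constant, and the inward conormal is the positive unit vector of the $y_k$-axis. Along $\sigma_k$, in the direction of decreasing $z$,
\begin{equation}\label{tang}
dy_{k+1}=\tfrac12\bigl(|g|^{-\eps_k}-|g|^{\eps_k}\bigr)|dh| .
\end{equation}
\item The main part of $\gamma_k$ contains exactly one point $w_k$ with $|g|=1$, and $\log|g|$ has a simple zero there.
\item Near $q_k$, the surface is a quarter of an embedded horizontal end of growth $a_k$. More precisely, let $X_0$ be the intersection of the two lines over which the adjacent sides lie, and let $\xi=|z-q_k|$. Then $|X-X_0|$ is comparable to $\xi^{-1/2}$, and $\arg(X-X_0)\in[0,\pi/2]$. This argument equals $\phi+O(\xi)$ or $\phi-\pi+O(\xi)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
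We have $\phi=\pi$ on $\sigma_2$, and $\phi$ drops by $\pi m$ when we pass a point of exponent $m$ from left to right. This gives the table. The bounds follow because $\phi$ is bounded and harmonic.

Write $dh=h'dz$. On the real line, the derivatives of $X$ in the directions $1$ and $i$ are
\[
\tfrac12e^{i\phi}(|g|-|g|^{-1})h'\qquad\text{and}\qquad \tfrac i2e^{i\phi}(|g|+|g|^{-1})h'.
\]
The table and the sign of $h'$ give (2).

On a main part $\phi$ takes an extreme value, so Hopf's lemma shows that the derivative of $\log|g|$ along it does not vanish. Since $|g|$ runs between $0$ and $\infty$, we get (3).

Finally, expand \eqref{wei} in powers of $\sqrt{z-q_k}$. Only odd powers occur in $X-X_0$. The leading term is that of $-a_k/(2\bar g)$ for even $k$, and that of $a_kg/2$ for odd $k$. This gives (4).
\end{proof}

Interchanging $x_1$ and $x_2$ and reversing $\nu$ replaces $(\theta,\phi)$ by $(\pi/2-\theta,\,3\pi/2-\phi)$. It exchanges the two rows of the table. We use this symmetry to treat only one parity.

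Let $\cP_n$ be the space of choices of the vertices and of $\kappa$, modulo real M\"obius transformations. We may normalize $q_1=\infty$ and $q_n=0$, omitting the terms that contain $q_1$, and require $|g|^{\eps_n}/|z|^{1/2}\to1$ as $z\to0$. The remaining vertices then identify $\cP_n$ with an open cone in $\R^{2n-4}$. Thus $\cP_2$ is a point. Let $\cG_n\subset\cP_n$ be the open subset on which $|g|\ne1$ along all tails.

Denote by $y(\gamma_k)$ and $y(\sigma_k)$ the constant values of $y_k$ on these sides. The {\it period map\/} is $\Pi_n=(\Phi_3,\Lambda_3,\dots,\Phi_n,\Lambda_n)$, where
\[
\Phi_k=y(\gamma_{k-1})-y(\sigma_{k-1}),\qquad \Lambda_k=y(\sigma_k)-y(\gamma_{k-2}).
\]
A {\it solution with offset\/} $\lambda\ge0$ is a point with $\Pi_n=(0,\dots,0,\lambda)$. It is {\it regular\/} if it lies in $\cG_n$. We always translate a solution so that $y(\sigma_n)=\lambda$ and $y=0$ on every other side. In particular, $X(h_k)=0$ for $k<n$.

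Next we describe the part of $\cP_n$ near which the top end splits off. Let $n\ge3$, and put $c=c_{n-1}$ and $c'=c_{n-2}$. Then $c<2c'$, by strict concavity. The vector $a'=(a_1,\dots,a_{n-2},c')$ is generic, and $\cP_{n-1}$, $\cG_{n-1}$ and $\Pi_{n-1}$ will refer to it. Normalize
\[
q_1=\infty,\qquad q_{n-1}=0,\qquad q_n=u,\qquad h_n=u+\delta u .
\]
Fix the dilation by requiring that $g^{\eps_{n-1}}$ be a unimodular constant times
\[
f=\frac{z^{1/2}(z-b_{n-1})}{\sqrt{(z-u)(z-u-\delta u)}}\,E(z),\qquad E(0)=1,
\]
where $E$ collects the remaining factors. The other vertices define a point $t\in\cP_{n-1}$, and $(t,u,\delta)$ are coordinates on $\cP_n$. Put
\[
\tau=\frac\delta u,\qquad \tau_0=\frac{c(4c'-c)}{c'^2}>0,\qquad \alpha=\frac{c'(2c'-c)}{4c'-c}>0 .
\]

\begin{Lemma}\label{asy}
Let $u,\delta\to0$, with $t$ in a compact subset of $\cP_{n-1}$. Then the following hold uniformly.
\begin{enumerate}
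\item The first $2n-6$ components of $\Pi_n$ converge to $\Pi_{n-1}(t)$. If $t$ stays in a compact subset of $\cG_{n-1}$, the point eventually lies in $\cG_n$.
\item Up to a fixed sign, $\Phi_n=\frac{\pi c'}8\sqrt u\,\bigl((1+o(1))\tau-\tau_0+o(1)\bigr)$.
\item If $\tau\to\tau_0$, then $\sqrt u\,\Lambda_n\to\alpha$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Away from $0$, the data $(g,dh)$ converge to the data defined by $t$. Put $z=u\zeta$ and $b_{n-1}=u\beta$. Then $\beta\to1-c/c'<1$, and
\[
dh=-\frac{c'}2\,\frac{\zeta-\beta}{\zeta(\zeta-1)}\,H(u\zeta)\,d\zeta ,
\]
where $H$ is holomorphic in a fixed neighborhood of $0$ and $H(0)\to1$. On the tail between $0$ and $b_{n-1}$ we have $f=O(\sqrt u)$. This proves (1). Moreover,
\begin{align*}
f\,dh&=-\frac{c'}2\,u^{1/2}\,\frac{(\zeta-\beta)^2}{\zeta^{1/2}(\zeta-1)^2}\Bigl(1-\frac\delta{\zeta-1}\Bigr)^{-1/2}HE\,d\zeta,\\
f^{-1}dh&=-\frac{c'}2\,u^{-1/2}\,\zeta^{-3/2}\Bigl(1-\frac\delta{\zeta-1}\Bigr)^{1/2}\frac HE\,d\zeta .
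\end{align*}
Both forms are single-valued and real near the circle $|\zeta-1|=1/2$. Its upper half joins $\gamma_{n-1}$ to $\sigma_{n-1}$, and along it $dy_{n-1}=\pm\frac12\Im\bigl((f+f^{-1})dh\bigr)$. Hence $\Phi_n$ is $\pm\pi/2$ times the sum of the two residues on this circle. These residues are
\[
-\frac{c'}4\sqrt u\,(\tau_0+o(1))\qquad\text{and}\qquad \frac{c'}4\,\frac{\delta}{\sqrt u}\,(1+o(1)).
\]
This proves (2).

Fix a small $z_0>0$. By \eqref{tang},
\[
2\Lambda_n=\int_{h_n}^{z_0}\bigl(|f|^{-1}-|f|\bigr)|dh|+O(1).
\]
The integral of $|f|^{-1}|dh|$ is $(c'+o(1))u^{-1/2}$, by dominated convergence. Since $\int_\delta^\infty s^{-3/2}(s-\delta)^{-1/2}ds=2/\delta$, the integral of $|f\,dh|$ is
\[
\frac{c^2\sqrt u}{c'\delta}(1+o(1))+O(1).
\]
Thus $2\sqrt u\,\Lambda_n\to c'-c^2/(c'\tau_0)=2\alpha$.
\end{proof}

\section{Regular solutions and embeddedness}\label{s3}

In this section $n\ge3$, and $x$ is a solution with offset $\lambda\ge0$.

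\begin{Lemma}\label{pos}
In the interior of $D$ we have $x_1>0$ and $x_2>0$. On a side of index $k$ we have $y_{k+1}>0$.
\end{Lemma}

\begin{proof}
The harmonic function $x_1$ is nonnegative on the odd sides and has zero normal derivative on the even sides. By Lemma \ref{bdry}(4), its lower limit at each end is nonnegative. The maximum principle and reflection give the assertion. The same argument applies to $x_2$.
\end{proof}

The Jacobi field of rotations about the $x_3$-axis is
\[
\Theta=x_1\nu_2-x_2\nu_1=\frac{2r|g|}{1+|g|^2}\sin(\phi-\theta).
\]

\begin{Lemma}\label{rot}
In the interior of $D$ we have $0<\phi-\theta<\pi$, and so $\Theta>0$.
\end{Lemma}

\begin{proof}
Suppose that the set $\Omega$ of interior points with $\phi<\theta$ is not empty. On $\Omega$ we have $0<\phi<\theta<\pi/2$, so the Jacobi field $\nu_1+\nu_2$ is positive there. The quotient
\[
\frac{\Theta}{\nu_1+\nu_2}=\frac{r\sin(\phi-\theta)}{\cos\phi+\sin\phi}
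\]
is negative on $\Omega$ and satisfies an elliptic equation without a term of order zero. We claim that it tends to $0$ at every boundary point of $\Omega$. This contradicts the maximum principle.

The claim is clear at interior points of $D$. At a point of $\partial D$, the table shows that either $\theta\to0$ or $\liminf\phi\ge\pi/2$. In both cases $\theta-\phi\to0$ within $\Omega$, while $r$ stays bounded.

If $\Omega$ accumulates at $q_k$, then $\phi$ takes the values $0$ and $\pi/2$ on the two sides of $q_k$. In Lemma \ref{bdry}(4) we then have $X_0=0$, or else $k=n$ is odd and $X_0=\lambda$. Hence
\[
\theta\le\arg(X-X_0)=\phi+O(\xi),
\]
and $r(\theta-\phi)=O(\xi^{1/2})$ on $\Omega$. This proves the claim.

Thus $\phi\ge\theta$, and by symmetry $\phi-\theta\le\pi$. So $\Theta\ge0$. Near $h_n$, the function $\phi$ takes values in $(\pi/2,\pi)$, and there $\Theta>0$. The strong maximum principle finishes the proof.
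\end{proof}

We now regard $\gamma_k$ as a curve in the $(r,x_3)$-plane, directed from $q_k$ to $q_{k+1}$. Put $r_k=r(w_k)$.

\begin{Lemma}\label{curve}
Suppose that $\log|g|$ does not change sign on any tail. Then the solution is regular. The function $r$ has $w_k$ as its only critical point on $\gamma_k$, and this is a minimum. The curve $\gamma_k$ is simple. If it has a tail, each point of the tail is farther from the axis than the point of the main part at the same height.
\end{Lemma}

\begin{proof}
Let $k$ be even, and let primes denote derivatives in arclength. Then
\[
r'=\frac{|g|^2-1}{|g|^2+1},\qquad \nu=(x_3',0,-r').
\]
By the hypothesis and analyticity, $r$ decreases strictly up to $w_k$ and increases strictly after it.

Define the curvature $\varkappa$ by $(r'',x_3'')=\varkappa(-x_3',r')$. By minimality, the inward derivative of $\nu$ is $(0,-\varkappa,0)$. So the inward derivative of $\Theta$ is $-(x_3'+r\varkappa)$. Since $\Theta=0$ on $\gamma_k$, Hopf's lemma gives $x_3'+r\varkappa<0$. The function $J=rx_3'$ satisfies
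\[
J'=r'(x_3'+r\varkappa).
\]
Therefore $J$ is a strictly decreasing function of $r$ on each of the two branches issuing from $w_k$. Its value at $w_k$ is $r_k$. Its limits at $q_k$ and $q_{k+1}$ are $-a_k$ and $a_{k+1}$. Hence
\begin{equation}\label{J}
r_k\ge J>-a_k\ \text{ before }w_k,\qquad r_k\ge J>a_{k+1}\ \text{ after }w_k .
\end{equation}
Since $a_k<a_{k+1}$, both $-a_k$ and $a_{k+1}$ exceed $-r_k$. So $J>-r_k$ on all of $\gamma_k$. At a point of a tail with $|g|=1$, we would have $x_3'=-1$ and $J=-r<-r_k$. Thus the solution is regular.

The two branches are graphs $x_3=u_-(r)$ and $x_3=u_+(r)$ over $[r_k,\infty)$. By \eqref{J},
\[
\frac{r\,du_-/dr}{\sqrt{1+(du_-/dr)^2}}<a_k<a_{k+1}<\frac{r\,du_+/dr}{\sqrt{1+(du_+/dr)^2}} .
\]
Hence $u_-<u_+$ for $r>r_k$, and $\gamma_k$ is simple.

The tail and the main part are graphs over the same interval of heights, and they meet only at their common endpoint. Near that point the tail is farther from the axis. It is therefore farther at every height.
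\end{proof}

In particular, a limit of regular solutions in $\cP_n$ is regular.

\begin{Thm}\label{emb}
A regular solution with offset $0$ extends by reflection to a complete embedded minimal surface of finite total curvature, with genus $n-2$ and growth vector $a$.
\end{Thm}

\begin{proof}
A level set of $x_3$ in $D$ is a finite union of compact arcs, which we orient by increasing $\psi$. Along them, \eqref{wei} gives
\[
dr=\tfrac12(|g|+|g|^{-1})\sin(\phi-\theta)\,d\psi .
\]
So $r$ increases strictly, by Lemma \ref{rot}.

Each arc starts on a tail or on the closure of $\bigcup\sigma_k$, and it ends on a main part. The function $x_3$ takes each value exactly once on the closure of $\bigcup\sigma_k$. If an arc ends on a side that has a tail, link it to the arc that starts on this tail at the same height. At a point $b_k$, the link has length zero.

The function $\psi$ increases along the arcs and is constant across the links. So there are no cycles, and tracing backwards from any arc leads to the unique starting point on the closure of $\bigcup\sigma_k$. The level set is thus a single chain. By Lemma \ref{curve}, $r$ also increases across the links. Therefore $(r,x_3)$ is injective on $D$.

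By Lemma \ref{pos}, the interior of $D$ lies in the open quadrant $\{x_1,x_2>0\}$. The sides lie in its two walls, and only the points $h_k$ lie on the axis. The four reflected copies of $D$ consequently form a smooth embedded surface. It has $n$ ends, of growths $a_1<\dots<a_n$. Its compactification is made of four $(2n-2)$-gons and has Euler characteristic
\[
4-2(2n-2)+(2n-2)=6-2n .
\]
The function $g$ is meromorphic on the compactification, so the total curvature is finite.
\end{proof}

\section{Degenerations of regular solutions}\label{s4}

We consider sequences of regular solutions with $n\ge3$. We suppress the index of the sequence and pass to subsequences freely. Put
\[
W=\{|g|=1\}\subset D,\qquad L=\max\{\lambda,\ \max_Wr\}.
\]

\begin{Prop}\label{blow}
Suppose that the growth vectors converge to an admissible vector and that $L\to\infty$. Then, along a subsequence, $\lambda/L$ has a positive limit. If the growth vector is fixed, the following also hold.
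\begin{enumerate}
\item Each of the sets $\{q_n,h_n\}$ and $\{q_{n-1},q_n,h_n\}$ is separated from the other vertices by half-annuli whose moduli tend to infinity.
\item For small fixed $\epsilon>0$, the set $D'=D\cap\{r\le\epsilon L\}$ is a disk. It is bounded by portions of $\gamma_1,\dots,\gamma_{n-2},\sigma_2,\dots,\sigma_{n-1}$ and by $n-1$ arcs in $\{r=\epsilon L\}$. The function $r$ is bounded on $W\cap D'$.
\end{enumerate}
\end{Prop}

\begin{proof}
Rescale the surfaces by $1/L$, and let $P=X/L$ be the projection to the closed quadrant $Q$. We call the half-axes $x_2=0$ and $x_1=0$ the even and the odd {\it ray}. Put
\[
p_*=\lim P(h_n),\qquad \hat\lambda=|p_*|,\qquad p_k=\lim P(w_k),\qquad \hat r_k=|p_k| .
\]

\smallskip\noindent{\it Step 1: The sheets.}
The total curvature of $D$ is bounded, since $g^2$ is a rational function of bounded degree. We use the estimate of Choi and Schoen \cite{cs}: if a geodesic ball of radius $\rho$ in a minimal surface has sufficiently small total curvature, the second fundamental form at its center is at most $C/\rho$.

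This estimate applies up to $\partial D$, by reflection. Indeed, two sides of the same parity have the same inward conormal, so they cannot approach each other where the curvature is bounded. Hence only boundedly many reflections are involved.

We obtain a finite set $S\subset Q$ such that the curvature of the rescaled surfaces is bounded over each compact subset of $Q\setminus S$. The gradient estimate for the bounded harmonic function $\psi$, which is conjugate to $x_3$, shows that the slope is $O(1/L)$ over such a set. Thus $P(W)$ converges into $S$.

Along $W$ the function $\phi$ is strictly monotone. So every component of $W$ contains two points of $\partial D$ with different values of $\phi$, and at least one of them is not on $\sigma_n$. It follows that $P(W)$ converges into
\[
S_0=(S\cap\partial Q)\cup\{0,p_*\}.
\]

Let $Q_\rho$ be $Q$ minus the disks of small radius $\rho$ about the points of $S_0$. This set is simply connected. Over it, $P$ is eventually a proper local diffeomorphism, and the only side not mapped into $\partial Q$ is $\sigma_n$. Hence $P^{-1}(Q_\rho)$ consists of $n$ graphs $D_1,\dots,D_n$, where $D_k$ contains the $k$-th end. We call them the {\it sheets}. In the limit each sheet covers $Q_\rho$, except that $D_n$ covers only $Q_\rho\cap\{y_n\ge\hat\lambda\}$.

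\smallskip\noindent{\it Step 2: The necks.}
A component of the preimage of the closed disk about $p\in S_0$ will be called a {\it block}. It is a disk, bounded by portions of $\partial D$ and by $m\ge1$ circular arcs belonging to distinct sheets. Let $p\ne0$, and suppose by symmetry that $p$ lies on the even ray. Each circular arc has one {\it outer\/} endpoint, at distance $|p|+\rho$ from the origin.

The sides are geodesics. Each circular arc turns by $\pi+o(1)$ and meets the sides almost orthogonally. The only exception occurs for $p=p_*$, where the arc on $D_n$ turns by $\pi/2+o(1)$; the block containing it then has an additional right angle at $h_n$. In either case the Gauss--Bonnet formula shows that the Gauss image of the block has area $2\pi(m-1)+o(1)$.

Let $l$ be the number of points $w_k$ in the block. We compute the same area by counting preimages outside small polar caps, which contain the images of the circular arcs. The even sides are mapped into the meridians $\phi=0$ and $\phi=\pi$. In the exceptional case, a portion of $\sigma_n$ is mapped into the meridian $\phi=\pi/2$. This portion begins and ends near the same pole, so it does not affect the count.

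Consequently the number of preimages is constant on each of the lunes $0<\phi<\pi$ and $\pi<\phi<2\pi$. It is zero on the second lune, since $\phi\le3\pi/2$. Crossing the meridian $\phi=0$ at the equator, we see from Lemma \ref{bdry}(3) that it is $l$ on the first. The area is therefore $2\pi l+o(1)$, and $l=m-1$.

By Lemma \ref{curve}, the portion of $\gamma_k$ through $w_k$ joins two outer endpoints. Hence $2(m-1)\le m$, and only two cases remain.
\begin{itemize}
\item $m=1$. Then the Gauss image lies in the polar caps, and the block does not meet $W$.
\item $m=2$. Then the block contains exactly one point $w_k$, and a portion of $\gamma_k$ joins the two outer endpoints. The other two endpoints are joined by a portion of $\partial D$ on which $r$ has a local maximum, or which passes through $h_n$. By Lemma \ref{curve}, this portion lies in the closure of $\bigcup\sigma_j$.
\end{itemize}
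In the second case we call the block the {\it $k$-th neck}. Beyond it, $r$ increases along both branches of $\gamma_k$. These branches can therefore pass only through blocks with $m=1$, and they stay on their sheets. So the $k$-th neck joins $D_k$ to $D_{k+1}$. It is present exactly for $k$ in
\[
K=\{k:\hat r_k>0\}.
\]

We claim that
\begin{equation}\label{notall}
K\ne\{1,\dots,n-1\}.
\end{equation}
Otherwise the necks connect all the sheets. As $D$ is simply connected, each block over the origin then has only one circular arc. This arc joins sides of opposite parity, so the block contains a vertex $h_j$. If $\hat\lambda=0$, there are $n$ such blocks and only $n-2$ such vertices. If $\hat\lambda>0$, the numbers are $n-1$ and $n-3$. Both are impossible.

\smallskip\noindent{\it Step 3: Balancing.}
Consider a sheet $D_k$, where $k<n$ or $\hat\lambda=0$. On it, $\psi$ converges to a bounded harmonic function on $Q$. By Step 2 and \eqref{psi}, the boundary value of the limit is $\frac\pi2c_k$ on the ray of parity $k$ beyond $p_k$. It is $\frac\pi2c_{k-1}$ on the other ray beyond $p_{k-1}$, and it is $0$ elsewhere.

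These values determine the limit. Hence the unscaled height $x_3$, up to a sign and additive constants, converges on $D_k$ to
\[
U_k=c_{k-1}G_{k-1}-c_kG_k,\qquad G_k(Z)=\tfrac12\log|Z^2-p_k^2| .
\]
The convergence is smooth away from $S\cup S_0$.

Put $K'=K$ if $\hat\lambda=0$, and $K'=K\setminus\{n-1\}$ otherwise. Let $k\in K'$, and let $e$ be the unit vector along the ray containing $p_k$. The integral of the $e$-component of the conormal around the $k$-th neck vanishes. The sides contribute nothing to it.

On a rescaled sheet with limit function $U$, the circular arc contributes
\[
\int e\cdot\mathbf n\,ds+\frac1{L^2}\int e\cdot\Bigl(\tfrac12|\nabla U|^2\,\mathbf n-\frac{\partial U}{\partial\mathbf n}\nabla U\Bigr)ds+o(L^{-2}),
\]
where $\mathbf n$ is the outward normal of the circle. The first integral is the value of $y_k/L$ at the inner endpoint minus its value at the outer endpoint. It equals $\lambda/L$ if the inner endpoint is on $\sigma_n$, and $0$ otherwise. In particular it is nonnegative.

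Write $U=\mu\log|Z-p_k|+\tilde U$, with $\tilde U$ harmonic near $p_k$. By residues, the second integral is $-\pi\mu\,\partial_e\tilde U(p_k)$. Here $\mu=-c_k/2$ on $D_k$, and $\mu=c_k/2$ on $D_{k+1}$. We conclude that $\partial_e(\tilde U_{k+1}-\tilde U_k)(p_k)\ge0$. Since $p_{k\pm1}$ lie on the other ray, this inequality reads
\begin{equation}\label{force}
\frac{c_k}2\ \ge\ c_{k-1}\,\frac{\hat r_k^2}{\hat r_k^2+\hat r_{k-1}^2}+c_{k+1}\,\frac{\hat r_k^2}{\hat r_k^2+\hat r_{k+1}^2}\qquad(k\in K').
\end{equation}

Suppose that $K'\ne\emptyset$, and let $\{i,\dots,j\}$ be a maximal interval in it. Multiply \eqref{force} by $c_k$ and sum over this interval. We get
\begin{equation}\label{vir}
\frac12\sum_{k=i}^jc_k^2\ \ge\ \sum_{k=i}^jc_{k-1}c_k+\vartheta\,c_jc_{j+1},
\end{equation}
where $0<\vartheta\le1$, and $\vartheta=1$ if $j+1\notin K$.

Let $i\ge2$. By \eqref{conc}, $c_{k-1}\ge c_k/2$ throughout the interval. This is strict for $k\ge3$, and also for $k=2$ if $n=3$. In the remaining case $j=2$, $n\ge4$, the last term of \eqref{vir} is positive. So \eqref{vir} fails.

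Let $i=1$. By \eqref{notall}, we have $j\le n-2$ and $j+1\notin K$. The right side of \eqref{vir} is then $\sum_{k=1}^jc_kc_{k+1}$. By \eqref{conc}, $c_{k+1}\ge c_k/2$ for these $k$, and this is strict for $k=1$ by admissibility. So \eqref{vir} fails again. Hence $K'=\emptyset$.

\smallskip\noindent{\it Step 4: Conclusion.}
If $\hat\lambda=0$, then $W$ contains a point with $r=L$. The block containing it is a neck, which contradicts $K=K'=\emptyset$. So $\hat\lambda>0$. Since $D$ is connected, $D_n$ must be attached to a neck, and thus $K=\{n-1\}$.

The circular arc on $D_{n-1}$ about $p_{n-1}$ cuts off a piece of $D$ that stays away from the axis. The only vertices of this piece are therefore $q_n$ and $h_n$, and the arc joins $\gamma_{n-1}$ to $\sigma_{n-1}$. The regions of $D_{n-1}$ between small concentric circles about $p_{n-1}$, and about $0$, are the half-annuli required in (1).

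The set $D'$ is the block over the origin, and it has the boundary described in (2). We have $L':=\max_{W\cap D'}r=o(L)$. Suppose that $L'\to\infty$, and rescale $D'$ by $1/L'$. Its $n-1$ outer arcs recede to infinity. Its sides and the boundary values of $\psi$ are those of a solution for $a'$ with offset $0$. So Steps 1--3 apply with $n-1$ in place of $n$; for $n-1=2$, the claim \eqref{notall} alone gives $K=\emptyset$. As at the beginning of this step, we reach a contradiction.
\end{proof}

\begin{Prop}\label{cpt}
Fix a generic vector $a$. Every sequence of regular solutions has a subsequence with one of the following properties.
\begin{enumerate}
\item It converges to a regular solution.
\item In the coordinates of Lemma \ref{asy}, $u\to0$ and $\tau\to\tau_0$, and $t$ converges to a zero of $\Pi_{n-1}$ in $\cG_{n-1}$.
\end{enumerate}
\end{Prop}

\begin{proof}
If $L$ is bounded, put $D^0=D$ and $n^0=n$. If $L\to\infty$, put $D^0=D'$ and $n^0=n-1$, and regard the collapsing set $\{q_{n-1},q_n,h_n\}$ as a single vertex $q_{n-1}$.

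In both cases there is a constant $L_0$ such that $D^0\cap\{r>L_0\}$ consists of $n^0$ graphs, each bounded by two adjacent sides. By the curvature estimate for minimal graphs and the gradient estimate for $\psi$, their slopes are at most $1$ along $r=R$, for a fixed large $R$.

Apply the divergence theorem to the field $(x_1,x_2,0)$ on $D^0\cap\{r\le R\}$. The divergence is $1+\nu_3^2$. The side $\sigma_n$ gives a nonpositive boundary term, and the other sides give none. So the area of $D^0\cap\{r\le R\}$ is bounded.

Suppose first that $n^0=2$. Use the coordinate in which $q_1=\infty$, $q_2=0$ and $w_1=-1$. Since $r(w_1)$ is bounded, the half-annuli of Proposition \ref{blow} separate $w_1$ from the collapsing set. So this set tends to $0$, and the data converge to the point $\cP_2$. From now on let $n^0\ge3$.

\smallskip\noindent{\it Only the points $h_k$ can collide.}
Consider two non-adjacent sides of $D^0$ that are not both of the form $\sigma_k$. Since $a$ is generic, $\psi$ takes different constant values on them. Since $|\nabla\psi|\le1$, the length of a curve joining them is bounded below.

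Such a curve must meet $\{r\le L_0\}$. So the length of its portion in $D^0\cap\{r\le R\}$ is also bounded below. Together with the area bound, this gives a positive lower bound for the extremal distance between the two sides.

Fix the positions of $q_1,q_2,q_3$, and let all vertices converge. A collision produces half-annuli of large modulus, and hence two non-adjacent sides at small extremal distance. It follows that every cluster of colliding vertices consists of points $h_k$ only.

\smallskip\noindent{\it The factor $\kappa$ stays in a compact subset of $(0,\infty)$.}
Suppose that $\kappa\to\infty$. Take a fixed arc joining the non-adjacent sides $\gamma_1$ and $\sigma_{n^0}$. It contains a point with $r\le L_0$. Hence $X/\kappa$ converges near this arc to a nonconstant holomorphic function, which vanishes at a point of the arc.

The limit extends holomorphically across the sides, and it maps the upper half-plane into $Q$. This is impossible: the image of a half-disk about a zero contains sectors of angle close to $\pi$. The case $\kappa\to0$ is the same, with an antiholomorphic limit.

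\smallskip\noindent{\it The points $h_k$ do not collide.}
Suppose that there is a cluster, and let $F=\prod(z-h_k)^{\eps_k}$ be the product over it. Near the cluster, $|g|$ is comparable to $|F|^{1/2}$, and $|dh|$ is comparable to $|dz|$. The zeros and poles of $F$ interlace, so the partial fraction expansions of $F$ and $1/F$ have bounded coefficients. For bounded $z$, therefore,
\begin{equation}\label{F}
|F(z)|^{\pm1}\le C/\operatorname{dist}(z,\text{cluster}).
\end{equation}
In particular, $X$ converges uniformly near the cluster. The limit vanishes at the point of collision, since $X(h_k)=0$ for $k<n$.

Suppose that the cluster has an even number of points. Then the two sides next to it have the same parity, say even. The limit of $x_1$ extends by reflection to a nonnegative harmonic function with an interior zero. So it vanishes identically. This is impossible, because the limit of $g$ is not constant.

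Suppose that the cluster has an odd number of points, at least three, and has diameter $d\to0$. Choose $\eps=\pm1$ so that $g^\eps$ is infinite at its two extreme points. Let $\sigma_k$ be its longest gap. Applying \eqref{F} after rescaling by $1/d$, we find that
\[
\int_{\sigma_k}|g|^{\eps}|dh|\asymp d^{1/2},\qquad \int_{\sigma_k}|g|^{-\eps}|dh|\asymp d^{3/2}.
\]
If $k<n-1$, both endpoints of $\sigma_k$ lie on the axis, and \eqref{tang} says that these integrals are equal. If $k=n-1$, then $h_n$ is an extreme point and $\eps=\eps_{n-1}$. In that case \eqref{tang} gives $\lambda<0$. Both conclusions are false.

\smallskip
Thus the data converge to a point of $\cP_{n^0}$, away from the collapsing set if there is one. The limit is a solution, and it is regular by Lemma \ref{curve}. If $n^0=n$, this is (1). If $n^0=n-1$, Proposition \ref{blow}(1) gives $u,\delta\to0$. By Lemma \ref{asy}(1), the limit is a zero of $\Pi_{n-1}$. Finally, $\Phi_n=0$ and Lemma \ref{asy}(2) give $\tau\to\tau_0$.
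\end{proof}

\section{Embedded surfaces with prescribed flux}\label{s5}

\begin{Thm}\label{deg}
For generic $a$, the set of zeros of $\Pi_n$ in $\cG_n$ is compact, and $\deg(\Pi_n,\cG_n,0)=\pm1$.
\end{Thm}

\begin{proof}
We use induction on $n$. For $n=2$, the space is a point and there are no equations. Let $n\ge3$, and write $\Pi_n=(\Psi,\Lambda_n)$. The set of regular solutions is
\[
Y=\cG_n\cap\{\Psi=0,\ \Lambda_n\ge0\}.
\]
Choose an open set $O$ with compact closure in $\cG_{n-1}$ that contains all zeros of $\Pi_{n-1}$ in $\cG_{n-1}$. Put
\[
B=O\times(\tau_0/2,\,2\tau_0),\qquad T=\{(t,\tau)\in B,\ 0<u<u_0\}.
\]
By Lemma \ref{asy}, we can choose $u_0$ so small that the following hold for $0<u\le u_0$.
\begin{enumerate}
\item The slice $\overline B\times\{u\}$ lies in $\cG_n$, and $\Psi$ has no zero on $\partial B\times\{u\}$.
\item The degree of $\Psi$ on $B\times\{u\}$ is $\pm\deg(\Pi_{n-1},O,0)=\pm1$.
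\item At each zero of $\Psi$ in this slice, $\alpha/2<\sqrt u\,\Lambda_n<2\alpha$.
\end{enumerate}
For (2), divide the last component of $\Psi$ by $\pm\pi c'\sqrt u/8$. The resulting map converges uniformly on $\overline B$ to $(\Pi_{n-1}(t),\tau-\tau_0)$.

By Proposition \ref{cpt} and (3), the set $Y\setminus T$ is compact, and so is $Y\cap\{\Lambda_n\le\mu\}$ for every $\mu\ge0$. The case $\mu=0$ is the first assertion. By homotopy invariance, the degree of $(\Psi,\Lambda_n-\mu)$ on $\cG_n$ does not depend on $\mu\ge0$.

For large $\mu$, all zeros of this map lie in $T$. On $T$, deform it linearly to $(\Psi,\ \alpha/\sqrt u-\mu)$. By (3), all zeros during the deformation satisfy
\[
\frac{\alpha}{2\mu}<\sqrt u<\frac{2\alpha}{\mu}.
\]
By (1), they stay in a compact subset of $T$. The last component of the deformed map is a strictly monotone function of $u$ alone. So the degree is, up to sign, that of $\Psi$ on a slice, and this is $\pm1$ by (2).
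\end{proof}

Theorems \ref{emb} and \ref{deg} prove Theorem \ref{B}. To remove the genericity, we use the following theorem of White \cite[Theorem 1.1]{wh}. A sequence of properly embedded minimal surfaces in $\R^3$ with locally bounded area and genus has a subsequence converging to a smooth properly embedded minimal surface. On each component of the limit, either the convergence is smooth with multiplicity one, or the component, if two-sided, is stable. A stable component is a plane \cite{fs}.

\begin{Thm}\label{main}
Every admissible vector $a\in\R^n$, $n\ge3$, is the growth vector of a complete embedded minimal surface of finite total curvature and genus $n-2$, symmetric in the planes $x_1=0$ and $x_2=0$.
\end{Thm}

\begin{proof}
Choose generic vectors $a^j\to a$. Let $M_j$ be the surfaces given by Theorems \ref{deg} and \ref{emb}. Their offsets are zero, so $L$ is bounded by Proposition \ref{blow}.

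As in the proof of Proposition \ref{cpt}, there is a fixed $R$ such that $M_j\cap\{r\ge R\}$ consists of $n$ graphs of slope at most $1$. After vertical translations and passage to a subsequence, each of them converges smoothly to an exterior minimal graph. The vertical flux of the $k$-th limit is $2\pi a_k$, so its growth is $a_k$.

Translate $M_j$ vertically so that its top graph passes through $(R,0,0)$. By the monotonicity formula, $M_j$ has area at most $n\pi\rho^2$ in every ball of radius $\rho$. Apply White's theorem, and let $M$ be the component of the limit that contains the limit of the top graphs. Since $a_n>0$, it is not a plane. It is two-sided, being properly embedded. Hence the convergence to $M$ is smooth, with multiplicity one.

The surface $M$ has finite total curvature, and all its ends are parallel to the top one. So $M\cap\{r\le R+1\}$ is compact. For large $j$, a union of components of $M_j\cap\{r\le R+1\}$ converges smoothly to this set. But $M_j\cap\{r\le R+1\}$ is connected, since it arises from $M_j$ by removing annular ends. Therefore the whole of it converges.

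It follows that $M$ is diffeomorphic to $M_j$, and that its ends are the $n$ limit graphs, in the same order. Thus $M$ has genus $n-2$ and growth vector $a$. The two symmetries pass to the limit.
\end{proof}

Together with the necessity of \eqref{ord}, this proves Theorem \ref{A}.

\begin{Exa}
For $n\ge4$, the vector $a=(-1,\dots,-1,n-1)$ is admissible. So there is an embedded minimal surface of genus $n-2$ whose lowest $n-1$ ends are asymptotic to congruent half-catenoids. For $n=3$ this vector is not admissible. There $c_2=2c_1$, so equality holds in \eqref{vir} for $i=j=2$, and the constant $\alpha$ of Lemma \ref{asy} vanishes. This is why the argument leaves out the case of three ends with two equal growths.
\end{Exa}

\end{document}
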